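\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,mathtools}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Qbar{\overline{\mathbb Q}}
\def\AZ{\mathrm{AZ}}
\def\id{\mathrm{id}}
\def\crit{\mathrm{crit}}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Independence of Canonical Adelic Measures]{Uniform Independence of Canonical Adelic Measures \\ and Non-degeneracy of the Arakelov--Zhang Pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

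\begin{document}

\begin{abstract}
We prove that the canonical adelic measures of rational maps over $\Qbar$ are linearly independent, apart from relations among conjugates of power maps. Our main theorem makes this uniform. For $n$ dynamically unrelated, non-exceptional maps of degree at most $d$, we show that $\|\sum a_i\mu_{f_i}\|^2\geq c(n,d)\sum |a_i|^2H(f_i)$, where $H\geq 1$ is a moduli height. As a consequence, the determinant of the matrix of Arakelov--Zhang pairings is, in absolute value, at least a constant times the product of the moduli heights. We also prove that canonical heights of non-exceptional maps, pulled back to any variety, are algebraically independent unless two of them are proportional. The local input is a mutual singularity theorem for canonical measures over $\C$ and over non-Archimedean fields of residue characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

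Let $f$ be a rational map defined over a number field $K$. All maps that we iterate have degree at least $2$. Attached to $f$ are its set $\Prep(f)$ of preperiodic points, its Call--Silverman height $\hat h_f$, and its \textit{canonical adelic measure} $\mu_f=(\mu_{f,v})_{v\in M_K}$. Each of the three determines the other two \cite{PST}. Oberly \cite{Ob} placed the measures $\mu_f$ in an inner product space, with norm
\[ \|\mu\|^2=\sum_{v\in M_K}r_v\iint\log\frac1{||x,y||_v}\,d\mu_v(x)\,d\overline{\mu_v}(y), \]
where $||\cdot,\cdot||_v$ is the spherical kernel and $r_v=[K_v:\Q_v]/[K:\Q]$. He proved that, in each degree, $\|\mu_f\|^2$ is commensurate with $1+h(f)$, where $h(f)$ is the Weil height of the coefficients of $f$. Distances in this space are given by the \textit{Arakelov--Zhang pairing} \cite{Fi,Ob}:
\begin{equation}\label{eq: az}
(f,g)_{\AZ}=\tfrac12\|\mu_f-\mu_g\|^2 .
\end{equation}

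Lower bounds for these distances control the number of common preperiodic points of two maps. DeMarco, Krieger, and Ye \cite{DKY} found such a bound for quadratic polynomials, and conjectured that two maps of degree $d$ with different preperiodic sets share boundedly many preperiodic points. This was proved for general pairs by DeMarco and Mavraki \cite{DM2}, for polynomials by Gong and Yap \cite{GY}, and recently in full by Ji and Yap \cite{JY} and by DeMarco and Mavraki \cite{DM3}. In particular, Ji and Yap show that a non-zero pairing of two non-exceptional maps of the same degree is bounded below by a constant times their moduli heights.\\

These results concern one or two vectors at a time. They do not say whether three or more canonical measures can be linearly dependent, or nearly so. That is the subject of this article. Call a map \textit{exceptional} if it is a Latt\`es map, or is conjugate to a power map $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. Our first theorem shows that only power maps take part in linear relations.

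\begin{thm}\label{thm: linear}
Let $f_1,\dots,f_n$ be rational maps over $\Qbar$ with pairwise distinct sets of preperiodic points. If $\sum a_i\mu_{f_i}=0$, then $a_i=0$ for every $f_i$ which is not conjugate to a power map.
\end{thm}

An irreducible curve in $\P^1\times\P^1$ which dominates both factors is \textit{$(f,g)$-special} if it is preperiodic under $(f^a,g^b)$ for some $a,b\geq1$. We say that $f$ and $g$ are \textit{related} if such a curve exists. Put
\[ H(f)=1+\inf\{h(\phi^{-1}\circ f\circ\phi):\phi\in \mathrm{PGL}_2(\Qbar)\}. \]
This is commensurate with $1+h_{\mathrm M_d}(f)$, where $h_{\mathrm M_d}\geq0$ is an ample height on the moduli space of maps of degree $d$ (\cite{Si}, Lemma 6.32). The main result of this article is the following uniform version of Theorem \ref{thm: linear}.

\begin{thm}\label{thm: main}
Let $n\geq1$, $d\geq2$ and $A\geq1$. There is a constant $c=c(n,d,A)>0$ with the following property. Let $f_1,\dots,f_n$ be non-exceptional rational maps over $\Qbar$ of degree at most $d$. Assume that
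\begin{enumerate}
\item[(a)] no two of the $f_i$ are related, or that
\item[(b)] the sets $\Prep(f_i)$ are pairwise distinct, and $h(f_i)\leq A\,H(f_i)$ for each $i$.
\end{enumerate}
Then, for all $a_1,\dots,a_n\in\C$,
\[ \Big\|\sum_{i=1}^na_i\mu_{f_i}\Big\|^2\geq c\sum_{i=1}^n|a_i|^2H(f_i). \]
\end{thm}

The constant depends neither on the field of definition nor on the $a_i$. For $n=1$ the theorem follows from Oberly's lower bound, and for $n=2$, equal degrees and $a=(1,-1)$ it follows from the height gap of Ji and Yap. The weights $H(f_i)$ are of the right order, since in case (b) the reverse inequality follows from Oberly's upper bound. Monic centered polynomials satisfy $h(f)\leq A(d)H(f)$ by \cite{In1}, so we obtain a two-sided estimate for them.

\begin{cor}\label{cor: poly}
Let $f_1,\dots,f_n\in\Qbar[z]$ be non-exceptional, monic, centered polynomials of degree at most $d$, with pairwise distinct sets of preperiodic points. Then
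\[ \Big\|\sum_{i=1}^na_i\mu_{f_i}\Big\|^2\asymp\sum_{i=1}^n|a_i|^2\big(1+h(f_i)\big), \]
with implied constants depending only on $n$ and $d$.
\end{cor}

For the Arakelov--Zhang pairing, the two theorems give non-degeneracy and a lower bound for the determinant. DeMarco and Mavraki \cite{DM1} proved a non-degeneracy theorem in a similar spirit for sections of an elliptic surface.

\begin{cor}\label{cor: matrix}
Let $n\geq2$, let $f_1,\dots,f_n$ be as in Theorem \ref{thm: linear}, and assume that at most one of them is conjugate to a power map. Let $M$ be the matrix with entries $(f_i,f_j)_{\AZ}$.
\begin{enumerate}
\item The matrix $M$ is non-singular, of signature $(1,n-1)$.
\item If $\sum a_i\hat h_{f_i}$ vanishes at infinitely many preperiodic points of each $f_j$, then all $a_i$ are zero.
\item Under the hypotheses of Theorem \ref{thm: main}, $|\det M|\geq\frac12c^nH(f_1)\cdots H(f_n)$.
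\end{enumerate}
\end{cor}

One can also allow non-linear relations, and heights evaluated at different points. The N\'eron--Tate height satisfies an identity in two variables, the parallelogram law. The next theorem shows that heights of non-exceptional maps satisfy no identity of this kind.

\begin{thm}\label{thm: algebraic}
Let $V$ be an irreducible quasi-projective variety over $\Qbar$, let $\phi_1,\dots,\phi_n:V\to\P^1$ be non-constant morphisms, and let $f_1,\dots,f_n$ be non-exceptional rational maps over $\Qbar$. The following are equivalent:
\begin{enumerate}
\item the functions $\hat h_{f_i}\circ\phi_i$ on $V(\Qbar)$ are algebraically dependent over $\R$;
\item for some $i\neq j$, the image $(\phi_i,\phi_j)(V)$ lies in an $(f_i,f_j)$-special curve;
\item two of these functions are proportional.
\end{enumerate}
\end{thm}

All of these results rest on one local statement. Let $\Omega$ be either $\C$, or a complete, algebraically closed, non-trivially valued non-Archimedean field of residue characteristic $0$ with a countable dense subset. Write $L(f)$ for the Lyapunov exponent of the canonical measure of a map $f$ over $\Omega$.

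\begin{thm}\label{thm: singular}
Let $f$ and $g$ be rational maps over $\Omega$. Assume that $f$ is non-exceptional if $\Omega=\C$, and that $L(f)>0$ otherwise. Let $\sigma$ be an injective analytic map on a disc $U$, whose graph lies in an irreducible algebraic curve $\Gamma$. Then either $\mu_f$ and $\sigma^*\mu_g$ are mutually singular on $U$, or $\Gamma$ is $(f,g)$-special.
\end{thm}

For measures which are proportional on an open set, results of this type are due over $\C$ to Levin \cite{Le}, Levin and Przytycki \cite{LP}, Ghioca, Nguyen, and Ye \cite{GNY}, Dujardin, Favre, and Gauthier \cite{DFG}, and Ji and Xie \cite{JX}. The last two papers also treat certain equivalent measures. The non-Archimedean case of proportional measures is the rigidity theorem of Ji and Yap \cite{JY}. A linear relation with three or more terms gives much less information: it shows only that two of the measures overlap on some Borel set.

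As in \cite{LP,JX,JY}, we magnify $\sigma$ at a typical point. The magnified maps now preserve the measures only approximately. The main step is to show that a map close to the identity cannot approximately preserve $\mu_f$ unless it is the identity (Proposition \ref{prop: gap}). For this we magnify again until the displacement becomes visible, and a renewal estimate lets us stop at the right scale. Magnification is used to prove singularity of invariant measures on the circle by Hochman \cite{Ho}.

To pass to Theorem \ref{thm: main} we follow the strategy of Ji and Yap. Ingram's theorem \cite{In2} supplies a place with large Lyapunov exponent, and at that place we degenerate along an ultrafilter, as in the work of Luo \cite{Lu} and Favre and Gong \cite{FG}. The additional difficulty is that the heights of the maps, the sizes of the coordinate changes between them, and the coefficients $a_i$ may all grow at different rates.

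\begin{rem}
The constant in Theorem \ref{thm: main} comes from a compactness argument and is not effective. Our proof does not cover Latt\`es maps, for which we obtain only Theorem \ref{thm: linear}. The theorem is false if one assumes only that the sets $\Prep(f_i)$ are distinct, and $c$ must depend on $n$; see Section \ref{sec: examples}.
\end{rem}

\subsection{Outline}
Section \ref{sec: prelim} fixes notation and recalls the results we use. Theorem \ref{thm: singular} is proved in Section \ref{sec: singular}, and Theorems \ref{thm: linear} and \ref{thm: algebraic} in Section \ref{sec: indep}. In Section \ref{sec: uniform} we prove Theorem \ref{thm: main} and Corollary \ref{cor: matrix}. Section \ref{sec: examples} shows by example that the hypotheses are needed.

\section{Preliminaries}\label{sec: prelim}

\subsection{Local Energy}
For a place $v$ of $K$, let $\C_v$ be the completion of an algebraic closure of $K_v$. Measures live on the Berkovich projective line over $\C_v$, which is the Riemann sphere if $v\mid\infty$. Let $\lambda=(\lambda_v)$ be the Arakelov adelic measure, so $\lambda_v$ is the spherical measure if $v\mid\infty$ and the point mass at the Gauss point otherwise. If $\mu$ has total mass $m$, then
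\begin{equation}\label{eq: mass zero}
\|\mu\|^2=\|\mu-m\lambda\|^2+\tfrac12|m|^2
\end{equation}
by Proposition 3.2 of \cite{Ob}. For a real adelic measure $\rho$ of mass zero, $\|\rho\|^2=\sum r_vE_v(\rho)$, where $E_v$ is the local logarithmic energy. It is a positive definite quadratic form on measures of mass zero with continuous potential, and it is invariant under M\"obius transformations \cite{BR,FRL1}. The norm does not change when $K$ is enlarged.

For $x\in\C_v$ and $r>0$, let $\lambda_{x,r}$ be the uniform measure on the circle of center $x$ and radius $r$ if $v\mid\infty$, and the point mass at the Berkovich point given by the closed disc $\overline D(x,r)$ otherwise. For $r<r'$, the measure $\lambda_{x,r}-\lambda_{x,r'}$ has energy $\log(r'/r)$ and potential
\[ \varphi_{x,r,r'}(y)=\log\max(|y-x|,r')-\log\max(|y-x|,r). \]
So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq: cs}
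\Big|\int\varphi_{x,r,r'}\,d\rho_v\Big|^2\leq E_v(\rho)\log(r'/r).
\end{equation}
If $u$ is subharmonic on the affine line with Riesz measure $\mu$, then Jensen's formula reads
\begin{equation}\label{eq: jensen}
\int\varphi_{x,r,r'}\,d\mu=\int u\,d\lambda_{x,r'}-\int u\,d\lambda_{x,r}=\int_r^{r'}\mu\big(\overline D(x,s)\big)\frac{ds}s .
\end{equation}

\subsection{Green's Functions and Lyapunov Exponents}
Let $f$ have degree $d$, and let $F$ be a homogeneous lift of $f$ with one coefficient equal to $1$. We use the Euclidean norm at infinite places and the maximum norm at finite places. Put
\[ \beta_v(F)=\log\|F\|_v+\log^+|\Res F|_v^{-1}+\begin{cases}1&\text{if }v\mid\infty,\\0&\text{if }v\nmid\infty.\end{cases} \]
Then $\beta_v(F)\geq0$ and $\sum r_v\beta_v(F)\ll_d1+h(f)$. The Green's function $G_{F,v}=\lim d^{-m}\log\|F^m\|_v$ satisfies
\begin{equation}\label{eq: green}
\big|G_{F,v}(X)-d^{-m}\log\|F^m(X)\|_v\big|\ll_d d^{-m}\beta_v(F)\qquad(m\geq0,\ X\neq0),
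\end{equation}
and $\mu_{f,v}$ is the Riesz measure of $x\mapsto G_{F,v}(x,1)$. Over any complete algebraically closed field, the canonical measure is ergodic, satisfies $f^*\mu_f=d\mu_f$, and has H\"older continuous potential \cite{FRL1,FRL2,Ly}. In particular, there is an $\alpha>0$ with
\begin{equation}\label{eq: holder}
\mu_f(D(x,r))\ll r^\alpha .
\end{equation}

The Lyapunov exponent is $L_v(f)=\int\log f^\#\,d\mu_{f,v}$, where $f^\#$ is the spherical derivative. Factor $\det DF(X)=\prod_{j=1}^{2d-2}(C_j\wedge X)$. Then
\begin{equation}\label{eq: demarco}
L_v(f)=-\log|d|_v+\sum_jG_{F,v}(C_j)-\frac2d\log|\Res F|_v .
\end{equation}
This is due to DeMarco \cite{De} over $\C$, and it holds over non-Archimedean fields of characteristic $0$ as well \cite{Ok}. By the product formula, $\sum r_vL_v(f)$ is the critical height $\hat h_{\crit}(f)$, the sum of the canonical heights of the critical points. Ingram \cite{In2} proved that $h_{\mathrm M_d}(f)\ll_d1+\hat h_{\crit}(f)$ if $f$ is not a Latt\`es map. For such $f$ we therefore have
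\begin{equation}\label{eq: ingram}
H(f)\ll_d1+\sum_vr_vL_v(f).
\end{equation}

\subsection{Special Curves and Symmetries}
We use two elementary facts. First, if $(f^r,g^s)(\Gamma)$ is special for some $r,s\geq0$, then so is $\Gamma$, because $(f^r,g^s)$ is finite and commutes with $(f^a,g^b)$. Second, if $(x,y)$ lies on a special curve, then $x\in\Prep(f)$ if and only if $y\in\Prep(g)$, because the orbit of $(x,y)$ stays in a curve which is finite over both factors. In particular, $\Prep(f)=\Prep(g)$ if the diagonal is special.

We also need two theorems on a non-exceptional complex map $f$. Zdunik \cite{Zd} proved that $\mu_f$ is singular with respect to area. The other is due to Levin \cite{Le}; see \cite{JX} for this formulation.

\begin{thm}[Levin]\label{thm: levin}
Let $f$ be a non-exceptional complex rational map, and let $U$ be a disc meeting its Julia set. If injective holomorphic maps $\tau_k:U\to\P^1(\C)$ converge to the identity and satisfy $\tau_k^*\mu_f=\mu_f$ on $U$, then $\tau_k=\id$ for large $k$.
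\end{thm}

\section{Mutual Singularity}\label{sec: singular}

In this section we work over $\Omega$. Discs are open, $tD$ is the disc with the same center as $D$ and $t$ times the radius, and $\|\nu\|_D$ is the total variation of a measure $\nu$ on $D$. By \textit{distortion} we mean Koebe's theorems if $\Omega=\C$, and otherwise the fact that an injective analytic function on a disc multiplies all distances by a constant. The differentiation theorem and the weak maximal inequality for centered discs hold for all finite Borel measures on $\Omega$. This follows from Besicovitch's covering theorem over $\C$, and from the fact that discs are nested or disjoint otherwise.

\subsection{Inverse Branches}
Let $f$ have degree $d$ and write $\mu=\mu_f$. Let $(\hat f,\hat\mu)$ be the natural extension, whose points are the two-sided orbits $\hat x=(x_m)_{m\in\Z}$. Write $f_{\hat x}^{-m}$ for the branch of $f^{-m}$ taking $x_0$ to $x_{-m}$. Any branch $\psi$ of $f^{-m}$ on a disc satisfies $\psi^*\mu=d^{-m}\mu$.

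\begin{lem}\label{lem: branches}
We have $L(f)>0$ if and only if $\mu(\P^1(\Omega))>0$. In this case $\mu$ is carried by $\Omega$, and for almost every $\hat x$ there is a disc about $x_0$ on which all the branches $f_{\hat x}^{-m}$ are defined and have images of spherical diameter tending to $0$.
\end{lem}

\begin{proof}
Over $\C$ both conditions always hold, and the last statement is standard (\cite{PU}, Section 11.2). Let $\Omega$ be non-Archimedean. By ergodicity, $\mu(\P^1(\Omega))$ is $0$ or $1$. Every Berkovich point $\xi$ satisfies $(f^m)^\#(\xi)\diam(\xi)\leq\diam(f^m(\xi))\leq1$. So if $L(f)>0$, Birkhoff's theorem shows that almost every point has diameter $0$.

Conversely, suppose that $\mu$ is carried by $\P^1(\Omega)$. It has no atoms there, since its potential is continuous. Choose the coordinate so that two residue classes have positive mass. We count branches as in \cite{Ly}. In residue characteristic $0$, finite \'etale covers of a disc are trivial, so $f$ has $d$ inverse branches on any disc without critical values. Let $D$ be a small disc containing no critical value of $f^N$. The images of $D$ under the branches of $f^{-m}$ are disjoint discs, so at most $2d-2$ of them contain a critical value of $f$, and none does if $m<N$. Hence, given $x_0\in D$, all the $f_{\hat x}^{-m}$ are defined on $D$ with probability at least $1-(2d-2)\sum_{m\geq N}d^{-m}$. Letting $N\to\infty$ shows that the branches exist for almost every $\hat x$.

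Now take $D$ inside a residue class, with $\mu(D)<1/2$, such that the set $E$ of those $\hat x$ with $x_0\in D$ whose branches are all defined on $D$ has positive measure. If $\hat x$ and $\hat y=\hat f^m\hat x$ lie in $E$ and $m\geq1$, then $f_{\hat y}^{-m}(D)$ is a disc which meets $D$ and has smaller mass. So it is a proper subdisc of $D$, and $(f^m)^\#(x_0)>1$. Integrating over $E$, with $m$ the first return time, gives $L(f)>0$. Finally, for $\hat x\in E$ and $m$ large, the disc $f_{\hat x}^{-m}(D)$ has small mass and so lies in one residue class. Its diameter is then $\diam(D)/(f^m)^\#(x_{-m})$, which tends to $0$ almost surely.
\end{proof}

For the rest of this section assume that $L(f)>0$. The next lemma says that, at \emph{every} small scale, a definite proportion of points can be magnified to a fixed disc.

\begin{lem}\label{lem: zoom}
Let $U_0\subset\Omega$ be a disc of positive mass. There is a disc $B$ centered on $\supp\mu$, with $100B\subset U_0$, and a constant $c_0>0$, such that the following holds for all sufficiently small $r>0$. For each $x$ in a subset of $B$ of mass at least $c_0$, there are a branch $\psi:100B\to\Omega$ of some $f^{-m}$ and a radius $s$ with
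\[ |\psi'|\asymp r\ \text{ on }2B,\qquad s\asymp r,\qquad\psi(2B)\subset D(x,s)\subset\psi(100B). \]
The implied constants do not depend on $r$ or $x$.
\end{lem}

\begin{proof}
By Lemma \ref{lem: branches} and Egorov's theorem, we can choose $B$ and a set $E$ of positive measure as follows: for $\hat x\in E$ we have $x_0\in B$, all $f_{\hat x}^{-m}$ are defined on $100B$, and the diameters of their images tend to $0$ uniformly on $E$. So there is an $m_*$ such that
\begin{equation}\label{eq: expansion}
\log|(f^m)'(x_0)|\geq2\quad\text{whenever }\hat x\in E,\ \hat f^m\hat x\in E,\ m\geq m_*.
\end{equation}
For $\hat x\in E$, let $0=m_0<m_1<\cdots$ be its return times to $E$, and put $S_j=\log|(f^{m_j})'(x_0)|$. Then $S_j\to\infty$, and $S_{j+1}-S_j\leq C(m_{j+1}-m_j)$ because $f^\#$ is bounded. Put $T=\log(1/r)$ and choose $j$ with $S_j\leq T<S_{j+1}$.

Suppose that $\lfloor T-S_j\rfloor=l$. Then $\hat y=\hat f^{m_j}\hat x$ lies in the set $E_l$ of points of $E$ whose first return time is at least $l/C$. For given $l$ and $\hat y$, by (\ref{eq: expansion}) there are at most $m_*$ integers $m$ with
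\[ \hat f^{-m}\hat y\in E\quad\text{and}\quad T-l-1<\log|(f^m)'(y_{-m})|\leq T-l. \]
Since $\hat\mu$ is invariant, the set of $\hat x\in E$ with $T-S_j\geq R$ has measure at most $m_*\sum_{l\geq R}\hat\mu(E_l)$, for any integer $R\geq1$. This series converges by Kac's lemma, and it does not involve $T$. Fix $R$ so that the bound is at most $\hat\mu(E)/2$.

For the remaining $\hat x$, take $x=x_0$ and $\psi=f_{\hat y}^{-m_j}$. If $r$ is small then $m_j$ is large, so $\psi(100B)$ is a small neighborhood of $x$. We have $y_0\in B$ and $r\leq|\psi'(y_0)|\leq e^Rr$, and the assertions follow by distortion.
\end{proof}

\subsection{Approximate Symmetries}
We first need a substitute for Montel's theorem.

\begin{lem}\label{lem: montel}
Let $D$ be a disc centered on $\supp\mu$, let $\mu'$ be a finite measure on $\Omega$, and let $\kappa>0$. Let $\sigma_k:D\to\Omega$ be uniformly bounded, injective analytic maps with $|\sigma_k'|\asymp1$ and $\|\sigma_k^*\mu'-\kappa\mu\|_D\to0$. Then a subsequence converges uniformly on $\frac12D$ to an injective map $\sigma_\infty$ with $\sigma_\infty^*\mu'=\kappa\mu$.
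\end{lem}

\begin{proof}
Over $\C$ this follows from the theorems of Montel and Hurwitz. Let $\Omega$ be non-Archimedean. Fix $x\in D\cap\supp\mu$ and $r>0$. The $\mu'$-mass of $D(\sigma_k(x),r)$ is bounded below for large $k$, so only finitely many of these discs are distinct. Thus the sequence $\sigma_k(x)$ is totally bounded. Since $\mu$ has no atoms, a diagonal argument gives a subsequence which converges at infinitely many points of $\frac12D$. Dividing $\sigma_k-\sigma_{k'}$ by the polynomial vanishing at $N$ of these points, with remainder, shows that $\limsup_{k,k'}\sup_{\frac12D}|\sigma_k-\sigma_{k'}|\ll2^{-N}$. So the subsequence converges uniformly on $\frac12D$. The limit multiplies distances by a non-zero constant, and $\sigma_\infty(D')=\sigma_k(D')$ for each subdisc $D'$ and all large $k$. This gives $\sigma_\infty^*\mu'=\kappa\mu$.
\end{proof}

\begin{prop}\label{prop: gap}
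Let $f$ be as in Theorem \ref{thm: singular}, and let $U$ be a disc centered on $\supp\mu$. Suppose that injective analytic maps $\tau_k:U\to\Omega$ converge uniformly to the identity, and that $\|\tau_k^*\mu-\mu\|_U\to0$. Then $\tau_k=\id$ for large $k$.
\end{prop}

\begin{proof}
Suppose, after passing to a subsequence, that no $\tau_k$ is the identity. Put $u_k=\tau_k-\id$, and let $\nu_k$ be the measure $|\tau_k^*\mu-\mu|$ on $U$.\\

We begin by describing how to magnify such a sequence. Take $B$ from Lemma \ref{lem: zoom} with $U_0=\frac14U$. Let $r_k\to0$, and let $Y_k$ be any sets with $\mu(Y_k)\to0$. By the maximal inequality, the points $x$ with $\sup_s\nu_k(D(x,s))/\mu(D(x,s))>\nu_k(U)^{1/2}$ form a set of mass tending to $0$. So the lemma, with $r=r_k$, provides points $x_k\in B\setminus Y_k$, branches $\psi_k$ of $f^{-m_k}$, and discs $D_k=D(x_k,s_k)$, such that $\nu_k(D_k)/\mu(D_k)\to0$.

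Assume that $|u_k|\asymp\epsilon_k$ on $D_k$, where $\epsilon_k/r_k$ is less than a small constant. Then $\tilde\tau_k=\psi_k^{-1}\circ\tau_k\circ\psi_k$ is defined on $B$. Since $\mu(D_k)\leq d^{-m_k}$, it satisfies
\begin{equation}\label{eq: magnified}
|\tilde\tau_k-\id|\asymp\epsilon_k/r_k\ \text{ on }B,\qquad\|\tilde\tau_k^*\mu-\mu\|_B=d^{m_k}\nu_k(\psi_k(B))\leq\frac{\nu_k(D_k)}{\mu(D_k)}\to0 .
\end{equation}
We apply this construction twice.\\

The first application makes the displacement nearly constant in size. Put $T_k=-\log\sup_{\frac14U}|u_k|$, which tends to infinity. By Jensen's formula, $u_k$ has $O(T_k)$ zeros in $\frac12U$. Let $Y_k$ be the set of points within $2e^{-\sqrt{T_k}}$ of one of them. Then $\mu(Y_k)\to0$ by (\ref{eq: holder}). Take $r_k=e^{-T_k/2}$. We claim that $|u_k|\asymp|u_k(x_k)|$ on $D_k$.

If $\Omega$ is non-Archimedean, this holds because $u_k$ has no zero in $D_k$. Over $\C$, write $u_k=P_kw_k$, where $P_k$ is the monic polynomial with the same zeros as $u_k$ in $\frac12U$. The maximum principle gives $\log|w_k|\leq O(T_k)$ on $\frac34U$, and $\log|w_k|\geq-O(T_k)$ at some point of $\frac14U$. Since $w_k$ has no zero in $\frac12U$, Harnack's inequality gives $|w_k'/w_k|\ll T_k$ on $\frac13U$. Therefore $|u_k'/u_k|\ll T_ke^{\sqrt{T_k}}=o(1/r_k)$ on $D_k$, which proves the claim.

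Since $0<|u_k(x_k)|/r_k\leq e^{-T_k/2}$, we may use (\ref{eq: magnified}) and replace $(U,\tau_k)$ by $(B,\tilde\tau_k)$. So we may assume that $|u_k|\asymp\epsilon_k$ on all of $U$, where $\epsilon_k>0$ and $\epsilon_k\to0$.\\

For the second application, fix a small $\eta>0$, and take $r_k=\epsilon_k/\eta$ and $Y_k=\emptyset$. By (\ref{eq: magnified}) and Lemma \ref{lem: montel}, we obtain an injective analytic map $\tau$ on $\frac14B$ with
\[ \tau^*\mu=\mu\quad\text{and}\quad|\tau-\id|\asymp\eta . \]
Neither the disc nor the implied constants depend on $\eta$. Over $\C$, letting $\eta\to0$ contradicts Theorem \ref{thm: levin}.

Let $\Omega$ be non-Archimedean. For $\eta$ small, $u=\tau-\id$ has Lipschitz constant less than $1$. Let $x\in\supp\mu$ be the center of $B$ and put $s=|u(x)|$. By induction, $|\tau^j(x)-x-ju(x)|<s$ for all $j\geq0$. As the residue characteristic is $0$, the discs $\tau^j(D(x,s))=D(x+ju(x),s)$ are pairwise disjoint. They all have the same positive mass, which is impossible.
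\end{proof}

\subsection{Proof of Theorem \ref{thm: singular}}
Let $d'=\deg g$ and $\nu=\sigma^*\mu_g$, and suppose that $\mu$ and $\nu$ are not mutually singular. Then $\mu_g$ charges $\P^1(\Omega)$, so Lemma \ref{lem: branches} applies to $g$ as well as to $f$. By the differentiation theorem, for each $x$ in a set of positive $\mu$-mass there is a $\kappa\in(0,\infty)$ with
\begin{equation}\label{eq: density}
\|\nu-\kappa\mu\|_{D(x,s)}=o\big(\mu(D(x,s))\big)\quad\text{as }s\to0.
\end{equation}
On this set $\mu$ is absolutely continuous with respect to $\nu$. So we may take $x$ to be typical for $\mu_f$ and $y=\sigma(x)$ to be typical for $\mu_g$.

Fix a small $\epsilon>0$. By Lemma \ref{lem: branches} and the theorems of Egorov and Birkhoff, there are $\delta>0$, a compact set $Z\subset\Omega\cap\supp\mu$, and a set of integers $m$ of lower density at least $1-\epsilon$, with the following properties. The point $f^m(x)$ lies in $Z$, the branch $\psi_m$ of $f^{-m}$ taking $f^m(x)$ to $x$ is defined on $D(f^m(x),\delta)$, and the diameter of its image tends to $0$ as $m\to\infty$. The same holds for $g$ and $y$, with the same $\delta$, for a set of integers $l$ of lower density at least $1-\epsilon$. Let $\chi_l$ be the corresponding branch of $g^{-l}$, followed by $\sigma^{-1}$. Thus
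\[ \psi_m^*\mu=d^{-m}\mu_f\quad\text{and}\quad\chi_l^*\nu=d'^{-l}\mu_g . \]
If $\epsilon$ is small in terms of $d$ and $d'$, there are infinitely many such pairs $(m,l)$ with $l=\lfloor m\log d/\log d'\rfloor$. For these, $d^m\asymp d'^{\,l}$.

Put $r=|\psi_m'(f^m(x))|$ and $r'=|\chi_l'(g^l(y))|$. We claim that $r\asymp r'$. By distortion, a disc $D(x,Cr')$ contains $\chi_l(D(g^l(y),\delta/2))$, so its $\nu$-mass is $\gg d'^{-l}$. If $r'/r\to0$ along a subsequence, this disc lies in the image under $\psi_m$ of a disc of radius tending to $0$, so its $\mu$-mass is $o(d^{-m})$ by (\ref{eq: holder}). This contradicts (\ref{eq: density}). The case $r/r'\to0$ is symmetric.

Choose a sequence of such pairs $(m_k,l_k)$, strictly increasing in both entries, along which $f^{m_k}(x)$ converges to a point $z\in Z$ and $\kappa d'^{\,l_k}d^{-m_k}$ converges to some $\kappa'>0$. By the claim and distortion, there is a disc $D$ about $z$ on which the maps
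\[ \sigma_k=\chi_{l_k}^{-1}\circ\psi_{m_k}=g^{l_k}\circ\sigma\circ\psi_{m_k} \]
are defined, injective and uniformly bounded, with $|\sigma_k'|\asymp1$. If $D$ is small enough, then $\psi_{m_k}(D)$ lies in a disc about $x$ of $\mu$-mass at most $d^{-m_k}$. Hence (\ref{eq: density}) gives $\|\sigma_k^*\mu_g-\kappa'\mu\|_D\to0$.

By Lemma \ref{lem: montel} we may assume that the $\sigma_k$ converge uniformly on $\frac12D$. Then the maps $\tau_k=\sigma_{k+1}^{-1}\circ\sigma_k$ satisfy the hypotheses of Proposition \ref{prop: gap} on $\frac14D$. So $\sigma_k=\sigma_{k+1}$ for large $k$. The graph of $\sigma_k$ lies in the irreducible curve $\Gamma_k=(f^{m_k},g^{l_k})(\Gamma)$, and therefore $\Gamma_k=\Gamma_{k+1}$. Thus $\Gamma_k$ is invariant under $(f^{m_{k+1}-m_k},g^{l_{k+1}-l_k})$, and $\Gamma$ is special. \qed

\section{Linear and Algebraic Independence}\label{sec: indep}

\subsection{Proof of Theorem \ref{thm: linear}}
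We use only the relation at one Archimedean place. If $f_i$ is non-exceptional, then Theorem \ref{thm: singular} with $\sigma=\id$ shows that $\mu_{f_i}$ is singular with respect to each of the other measures. So $a_i=0$, and we may assume that all the maps are exceptional.

The measures of power and Chebyshev maps are carried by circles, while those of Latt\`es maps are absolutely continuous with respect to area. So the two kinds of terms cancel separately. Choose the coordinate so that $\infty$ is not postcritical for any of the maps. The measure of a Latt\`es map whose orbifold has weights $e_b$ has density proportional to $|w|^2$, where $w=\prod_b(z-b)^{1/e_b-1}$. The orbifold determines the covering by an elliptic curve, and so determines the preperiodic points \cite{Mi}. Hence the functions $w_i$ of our Latt\`es maps have distinct monodromy characters, and their germs at a general point are linearly independent. A relation $\sum c_i|w_i|^2=0$ polarizes to $\sum c_iw_i(z)\overline{w_i(z')}=0$, which forces all $c_i$ to vanish. So the Latt\`es maps have coefficient zero.

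Two circles meet in a finite set, so the remaining terms cancel on each circle separately. Take the circle to be $\P^1(\R)$, with $\infty$ a general point of it. The measure of a conjugate of a power map is a Poisson measure, whose density is a rational function. The measure of a conjugate of a Chebyshev map has density proportional to
\[ \frac1{|x-e|\sqrt{|(x-b)(x-b')|}} \]
on the arc from $b$ to $b'$ which omits $e$. Here $b,b',e$ correspond to $-2,2,\infty$, so $(\{b,b'\},e)$ determines the preperiodic points. On a small interval in this arc, our relation is an identity of algebraic functions. The terms with given branch points $\{b,b'\}$ must cancel among themselves. They have distinct poles $e$, so their coefficients are zero. \qed

\subsection{Proof of Theorem \ref{thm: algebraic}}
Clearly (3) implies (1). For (2) $\Rightarrow$ (3), we may apply iterates and assume that the special curve is invariant under $(f_i^a,f_j^b)$. These two iterates then have the same degree. Let $x,y$ be the coordinate functions on the curve. The function $\hat h_{f_i}(x)/\deg x-\hat h_{f_j}(y)/\deg y$ is a height for a divisor of degree zero, so it is $O(1+\hat h_{f_i}(x)^{1/2})$. It is multiplied by $\deg f_i^a$ at each iteration, and so it vanishes.\\

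Now assume that (1) holds and (2) fails. We first reduce to a curve. For each $i$, choose two points of $V$ at which $\phi_i$ takes different values. For each pair with $(\phi_i,\phi_j)$ dominant, choose a point at which $\phi_i$ is preperiodic and $\phi_j$ is not. There is an irreducible curve in $V$ through all these points. On it the $\phi_i$ are non-constant, (1) holds, and (2) still fails. Let $C$ be its smooth projective model. Fix a very ample line bundle $\mathcal L$ on $C$ with an adelic metric, and a totally complex number field $K$ over which everything is defined.

For a divisor $D$ on $C$, let $\hat h(D)\in\R^n$ be the vector with entries $\sum_{x\in D}\hat h_{f_i}(\phi_i(x))$. Put $\delta=(\deg\phi_i)_i$, and let $\pi:\R^n\to\R^n/\R\delta$ be the projection. For $a\in\R^n$ orthogonal to $\delta$, the measures $\rho_v=\sum a_i\phi_i^*\mu_{f_i,v}$ have mass zero. They vanish outside a finite set $S$ of places, containing the infinite places, away from which $C$, the $\phi_i$ and the $f_i$ have good reduction. The Mahler formula \cite{CLT} gives
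\begin{equation}\label{eq: mahler}
a\cdot\hat h(\dv s)=\gamma(a,m)+\sum_{v\in S}r_v\int\log\|s\|_v\,d\rho_v
\end{equation}
for every non-zero $K$-rational section $s$ of $\mathcal L^m$, where $\gamma(a,m)$ is independent of $s$. Since $\rho_v$ has continuous potential, each integral is a continuous function of $\dv s$ in the projective space $|\mathcal L^m|(K_v)$.

Let $\Lambda$ be the closure of the set of all $\pi(\hat h(D))/\deg D$, for $m\geq1$ and $D\in|\mathcal L^m|(K)$. It is convex, because divisors can be added. The universal divisor over $|\mathcal L^m|$ is geometrically irreducible. By Hilbert's irreducibility theorem with weak approximation (\cite{Se}, Section 3.5), each $D$ can be approximated at the places of $S$ by infinitely many $K$-irreducible divisors in $|\mathcal L^m|$. By (\ref{eq: mahler}) and Northcott's theorem, every point of $\Lambda$ is therefore a limit of points $\pi(\hat h(x))$, with $x\in C(\Qbar)$ and $\hat h_{f_1}(\phi_1(x))\to\infty$.

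Write the relation in (1) as a polynomial in $\hat h_{f_1}\circ\phi_1$ whose coefficients are polynomials in $\pi\circ\hat h$. By the previous paragraph, its leading coefficient vanishes on $\Lambda$. So the convex set $\Lambda$ has empty interior, and lies in an affine hyperplane. That is, there is a non-zero $a$ orthogonal to $\delta$ for which (\ref{eq: mahler}) is independent of $s$, for every $m$.

Fix a complex place $v$. By weak approximation and continuity, $\int\log\|s\|_v\,d\rho_v$ is the same for all non-zero complex sections of $\mathcal L^m$. Hence $\int\log|R|\,d\rho_v=0$ for every non-zero rational function $R$ on $C(\C)$. Applying this to $R-z$ for all $z\in\C$ shows that $R_*\rho_v=0$. Embed an affine part of $C$ in $\C^N$, and let $R$ run through the linear forms. We find that the Fourier transform of $\rho_v$ vanishes. As $\rho_v$ has no atoms, it follows that $\rho_v=0$.

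So two of the measures $\phi_i^*\mu_{f_i,v}$ and $\phi_j^*\mu_{f_j,v}$ are not mutually singular. Theorem \ref{thm: singular}, applied to a local branch of $\phi_j\circ\phi_i^{-1}$, shows that $(\phi_i,\phi_j)(C)$ is special. This is a contradiction. \qed

\section{Uniform Independence}\label{sec: uniform}

We now prove Theorem \ref{thm: main}. The real and imaginary parts of the $a_i$ contribute separately to both sides, so we take the $a_i$ real. Suppose that the theorem fails. Then there is a sequence of counterexamples, indexed by $k$, all satisfying (a) or all satisfying (b), in which the ratio of the two sides tends to $0$. We usually omit $k$ from the notation, and implied constants do not depend on it.

\subsection{Normalizations}
After reordering, rescaling and passing to a subsequence, we may assume that the degrees $d_i$ of the $f_i$ are constant, that $a_1=1$, and that
\begin{equation}\label{eq: maximal}
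a_i^2H(f_i)\leq H:=H(f_1)\qquad(1\leq i\leq n).
\end{equation}
Put $a_0=-\sum_{i\geq1}a_i$. Then $|a_i|\leq n\sqrt H$ for $0\leq i\leq n$. We may also assume that $H$ and each $a_i$ converge in $[-\infty,\infty]$. Call an index $i\geq1$ \textit{small} if $a_i\to0$, \textit{large} if $|a_i|\to\infty$, and \textit{medium} otherwise. The index $1$ is medium.

Write $f_i=\phi_i^{-1}\circ g_i\circ\phi_i$, where $\phi_i$ is a M\"obius transformation and $h(g_i)\leq A\,H(f_i)$. In case (b) we take $\phi_i=\id$. Put $\mu_i=\phi_i^*\mu_{g_i}=\mu_{f_i}$ for $i\geq1$, and $\mu_0=\phi_0^*\lambda$ with $\phi_0=\id$. The measure $\rho=\sum_{i=0}^na_i\mu_i$ has mass zero, and by (\ref{eq: mass zero}) there are $\epsilon=\epsilon_k>0$ tending to $0$ with
\[ \sum_vr_vE_v(\rho)\leq\epsilon H. \]
The local energies are M\"obius invariant. So we may replace each $\phi_i$, including $\phi_0$, by $\phi_i\circ\phi_1^{-1}$, and assume that $\phi_1=\id$. In case (a) we have no control over the other $\phi_i$.

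Let $F_i$ be a lift of $g_i$ with one coefficient equal to $1$, and let $z$ be the vector of all coefficients of the $F_i$ with $i$ medium. By (\ref{eq: maximal}), $h(z)\ll H$. Enumerate the polynomials with integer coefficients in these variables as $P_1,P_2,\dots$, and choose constants $C_l\geq1$ with $h(P_l(z))\leq C_lH$ for all $k$. Let $\theta_v=1$ if $v\mid\infty$, and $\theta_v=p^{-2}$ if $v\mid p$. Define
\begin{equation}\label{eq: budget}
b_v=\frac{E_v(\rho)}\epsilon+\sum_{i=1}^na_i^2\beta_v(F_i)+H\theta_v+\sum_{l:\,P_l(z)\neq0}\frac{\log^+|P_l(z)|_v^{-1}}{2^lC_l}.
\end{equation}
All terms are non-negative, and
\begin{equation}\label{eq: total}
\sum_vr_vb_v\ll H.
\end{equation}

Fix a non-principal ultrafilter on the indices $k$. From now on, limits and the words ``almost all'' refer to it. In each of the two cases below we will choose a place $v=v_k$, and use it to construct a limit $z^*$ of $z$ in an algebraically closed field of characteristic $0$. The last term of (\ref{eq: budget}) will ensure that, for every $l$,
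\begin{equation}\label{eq: type}
P_l(z^*)=0\quad\Longleftrightarrow\quad P_l(z)=0\text{ for almost all }k.
\end{equation}
The point $z^*$ will define maps $g_i^*$ of degree $d_i$, for $i$ medium.

\begin{lem}\label{lem: transfer}
Assume (\ref{eq: type}). Then $g_1^*$ is non-exceptional. If $i\neq1$ is medium, then in case (a) the maps $g_1^*$ and $g_i^*$ are not related, and in case (b) the diagonal is not $(g_1^*,g_i^*)$-special.
\end{lem}

\begin{proof}
By (\ref{eq: type}), a constructible set defined over $\Q$ contains $z^*$ if and only if it contains $z$ for almost all $k$. A map is exceptional exactly when it has a parabolic orbifold. In fixed degree this is a constructible condition over $\Q$, by Chevalley's theorem. So is the existence of a special curve with given bidegree, exponents, period and preperiod, and so is the same condition on the diagonal. Thus a failure of the lemma would contradict the hypotheses on the $f_i$ for almost all $k$.
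\end{proof}

\subsection{Bounded Height}
Suppose that $H$ has a finite limit. Then all the $a_i$ are bounded. Since $\sum_{v\mid\infty}r_v=1$, by (\ref{eq: total}) there is an Archimedean place $v$ with $b_v\ll1$. Use it to regard all our data as complex. Then $z$ is bounded, and its limit $z^*$ satisfies (\ref{eq: type}). For $i$ medium, $\Res F_i$ is bounded away from $0$. So $g_i$ converges to a map $g_i^*$ of degree $d_i$, and $\mu_{g_i,v}\to\mu_{g_i^*}$ weakly. Also $E_v(\rho)\to0$, so $\rho_v\to0$ in the sense of distributions.

We pass to the limit in $\rho_v=\sum a_i\mu_{i,v}$. The small terms disappear. The measure $\mu_{0,v}$ tends to a smooth measure or to a point mass. Let $i$ be medium. If $\phi_i$ degenerates, then $\mu_{i,v}$ tends to a point mass, because $\mu_{g_i^*}$ has no atoms. Otherwise $\mu_{i,v}$ tends to $\mu_{f_i^*}$ for a conjugate $f_i^*$ of $g_i^*$, and $f_i^*=g_i^*$ in case (b).

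So $\mu_{g_1^*}$ is a linear combination of point masses, a smooth measure, and measures $\mu_{f_i^*}$ with $i\neq1$. But it is singular with respect to each of these, by Lemma \ref{lem: transfer}, Zdunik's theorem and Theorem \ref{thm: singular}. This is a contradiction.

\subsection{Unbounded Height}
Suppose that $H\to\infty$. By (\ref{eq: ingram}), $\sum r_vL_v(g_1)\gg H$ for large $k$. Comparing with (\ref{eq: total}), we find a place $v$ with
\begin{equation}\label{eq: place}
\ell:=L_v(g_1)>0\quad\text{and}\quad b_v\ll\ell .
\end{equation}
If $v$ is Archimedean for almost all $k$, or lies above a fixed prime for almost all $k$, then the term $H\theta_v$ shows that $\ell\gg H\to\infty$.

For a sequence $x=(x_k)$ with $x_k\in\C_{v_k}$, put $|x|=\lim|x_k|_v^{1/\ell}$. The sequences with $|x|<\infty$, modulo those with $|x|=0$, form an algebraically closed, non-trivially valued field $\Omega'$. By the preceding remark, its absolute value is non-Archimedean and equals $1$ on every non-zero integer. So its residue characteristic is $0$. We mark the class of a sequence with a star. By (\ref{eq: place}), $z^*$ is defined and satisfies (\ref{eq: type}), and $\Res F_i^*\neq0$ for $i$ medium.

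Represent $\phi_i$ by a matrix $M_i$ of norm $1$ over $\C_v$. Its limit $M_i^*$ is non-zero. Let $I$ be the set of medium indices for which $M_i^*$ is invertible, and for $i\in I$ let $f_i^*$ be the corresponding conjugate of $g_i^*$. We have $1\in I$ and $f_1^*=g_1^*$, and in case (b) $f_i^*=g_i^*$ for all medium $i$.

For each $i$, the measure $\phi_i^*\lambda_v$ has a center $y_i\in\C_v$ and a radius $s_i>0$. This means that it is $\lambda_{y_i,s_i}$ if $v$ is finite, and that it has density $s_i^2/\pi(|y-y_i|^2+s_i^2)^2$ if $v$ is infinite. Let $Y\subset\P^1(\Omega')$ be the finite set consisting of the limits $y_i^*$ and of the kernels of the singular matrices $M_i^*$.

Choose a countable, algebraically closed, non-trivially valued subfield $\Omega_0\subset\Omega'$ over which $z^*$, $Y$ and the $M_i^*$ are defined. Let $\Omega$ be its completion.

\begin{lem}\label{lem: limit}
We have $L(g_1^*)=1$. Moreover, $\sum_{i\in I}(\lim a_i)\,\mu_{f_i^*}$ gives mass zero to every closed Berkovich disc over $\Omega$ which does not meet $Y$.
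\end{lem}

\begin{proof}
For $i$ medium we have $\beta_v(F_i)\ll\ell$. So (\ref{eq: green}) shows that $\ell^{-1}G_{F_i,v}$ is within $O(d_i^{-m})$ of $\ell^{-1}d_i^{-m}\log\|F_i^m\|_v$, uniformly in $k$. It follows that $\ell^{-1}G_{F_i,v}(X)\to G_{F_i^*}(X^*)$ whenever $X^*\neq0$. The Jacobian of $F_1^*$ is non-zero, so we can choose the vectors $C_j$ in (\ref{eq: demarco}) to have non-zero limits. Dividing (\ref{eq: demarco}) by $\ell$ and passing to the limit gives $L(g_1^*)=1$.\\

Let $x^*\in\Omega_0$ and $0<r<r'$, and assume that $\overline D(x^*,r')$ does not meet $Y$. Put $\varphi=\varphi_{x,r^\ell,r'^{\,\ell}}$ and $\varphi^*=\varphi_{x^*,r,r'}$. Since $E_v(\rho)\ll\epsilon\ell$, inequality (\ref{eq: cs}) gives
\begin{equation}\label{eq: tested}
\sum_{i=0}^n\frac{a_i}\ell\int\varphi\,d\mu_{i,v}\to0 .
\end{equation}
We find the limit of each term. As $0\leq\varphi\leq\ell\log(r'/r)$, the small terms tend to $0$.

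Let $i$ be medium. The measure $\mu_{i,v}$ is the Riesz measure of $u_i(y)=G_{F_i,v}(M_i(y,1))$. For a vector-valued polynomial $Q(y)=\sum_jc_j(y-x)^j$, we have $\int\log\|Q\|\,d\lambda_{x,t}=\log\max_j\|c_j\|t^j$ if $v$ is finite. If $v$ is infinite, this holds up to an error bounded in terms of $\deg Q$, and then $\ell\to\infty$. Apply this to $Q(y)=F_i^m(M_i(y,1))$, which has a non-zero limit, and then let $m\to\infty$. We obtain
\[ \frac1\ell\int u_i\,d\lambda_{x,r^\ell}\to\int G_{F_i^*}(M_i^*(y,1))\,d\lambda_{x^*,r}(y), \]
and likewise for $r'$. If $i\in I$, the integrand on the right has Riesz measure $\mu_{f_i^*}$. If $i\notin I$, it is a constant plus the logarithm of the absolute value of a linear form which vanishes on the kernel of $M_i^*$. By (\ref{eq: jensen}), $\ell^{-1}\int\varphi\,d\mu_{i,v}$ tends to $\int\varphi^*\,d\mu_{f_i^*}$ in the first case and to $0$ in the second.

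Let $i$ be large. By (\ref{eq: place}) we have $\beta_v(F_i)\ll\ell/a_i^2$. So (\ref{eq: jensen}) and (\ref{eq: green}), with $m=0$, give
\[ \frac{|a_i|}\ell\Big|\int\varphi\,d\mu_{i,v}-\int\varphi\,d\phi_i^*\lambda_v\Big|\ll\frac{|a_i|\beta_v(F_i)}\ell\ll\frac1{|a_i|}\to0 . \]
It remains to bound $a_i\ell^{-1}\int\varphi\,d\phi_i^*\lambda_v$ when $i$ is large or zero. Since $y_i^*\notin\overline D(x^*,r')$, there is a $t>r'$ with $|y_i-x|_v\geq t^\ell$ for almost all $k$. If $v$ is finite, the integral is then $0$. If $v$ is infinite, the density of $\phi_i^*\lambda_v$ is at most $|y-y_i|^{-2}$, so the support of $\varphi$ has mass $\ll(r'/t)^{2\ell}$. In this case $|a_i|\leq n\sqrt H\ll\sqrt\ell$ and $\ell\to\infty$, so the term again tends to $0$.

Thus (\ref{eq: tested}) becomes $\sum_{i\in I}(\lim a_i)\int\varphi^*\,d\mu_{f_i^*}=0$. Use the last expression in (\ref{eq: jensen}), divide by $\log(r'/r)$, and let $r'$ decrease to $r$. This proves the lemma, since $\Omega_0$ is dense in $\Omega$.
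\end{proof}

By Lemmas \ref{lem: limit} and \ref{lem: branches}, $\mu_{g_1^*}$ is carried by $\Omega$ and has no atoms. So it charges a closed disc which does not meet $Y$. The closed subdiscs of this disc are nested or disjoint, and they generate its Borel sets. Hence $\sum_{i\in I}(\lim a_i)\,\mu_{f_i^*}$ vanishes on it. Since $a_1=1$, there is an $i\in I\setminus\{1\}$ such that $\mu_{g_1^*}$ and $\mu_{f_i^*}$ are not mutually singular. By Theorem \ref{thm: singular}, the diagonal is $(g_1^*,f_i^*)$-special. This contradicts Lemma \ref{lem: transfer}, and the proof of Theorem \ref{thm: main} is complete. \qed

\subsection{Proof of Corollary \ref{cor: matrix}}
If $a\in\R^n$ and $\sum a_i=0$, then expanding (\ref{eq: az}) gives
\begin{equation}\label{eq: quadratic}
\sum_{i,j}a_ia_j(f_i,f_j)_{\AZ}=-\Big\|\sum_ia_i\mu_{f_i}\Big\|^2 .
\end{equation}
By Theorem \ref{thm: linear} this is negative for $a\neq0$. So $M$ has $n-1$ negative eigenvalues. Its trace is zero, so the remaining eigenvalue is positive. This proves (1).

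By Theorem 1 of \cite{PST}, $\hat h_{f_i}$ tends to $(f_i,f_j)_{\AZ}$ along any sequence of distinct preperiodic points of $f_j$. So the hypothesis of (2) gives $Ma=0$, and $a=0$.

For (3), order the maps so that $H(f_1)\leq\dots\leq H(f_n)$. Apply (\ref{eq: quadratic}) and Theorem \ref{thm: main} to the vectors with $a_1=\dots=a_{j-1}=0$ and $\sum a_i=0$. By the min-max principle, $M$ has at least $n-j$ eigenvalues which are at most $-cH(f_j)$. So the product of the negative eigenvalues has absolute value at least $c^{n-1}H(f_1)\cdots H(f_{n-1})$. The positive eigenvalue is at least $(f_1,f_n)_{\AZ}\geq\frac c2H(f_n)$. \qed

\section{Examples}\label{sec: examples}

\subsection{Exceptional Maps}
Let $\alpha=(2+\sqrt{-1})/(2-\sqrt{-1})$ and $\alpha'=(3+2\sqrt{-1})/(3-2\sqrt{-1})$. At each place of $\Q(\sqrt{-1})$, at least one of these has absolute value $1$. The canonical measure of $tz^2$ at $v$ is $\lambda_{0,1/|t|_v}$, so
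\[ \mu_{\alpha\alpha'z^2}+\mu_{z^2}=\mu_{\alpha z^2}+\mu_{\alpha'z^2}. \]
The four maps have distinct sets of preperiodic points. Thus power maps must be excluded in Theorem \ref{thm: linear}. Theorem \ref{thm: algebraic} fails for Latt\`es maps. Take $V$ to be the square of an elliptic curve, and let the $\phi_i$ be the $x$-coordinates of $P$, $Q$, $P+Q$ and $P-Q$. The parallelogram law is then a linear relation, although every pair $(\phi_i,\phi_j)$ is dominant.

\subsection{Translates of One Map}
Let $f(z)=z^2+1$, and let $\mu_t$ be the canonical adelic measure of $f(z-t)+t$. For distinct primes $p$ and $q$, consider
\[ \rho=\mu_{1/p+1/q}-\mu_{1/p}-\mu_{1/q}+\mu_0 . \]
At a finite place, $\mu_t$ is the point mass $\lambda_{t,1}$, and one of $1/p$ and $1/q$ is integral. So $\rho$ vanishes at every finite place. At the infinite place its potential tends uniformly to $0$ as $p,q\to\infty$. Hence $\|\rho\|\to0$, although the four maps are non-exceptional and have distinct sets of preperiodic points. So the height condition in case (b) of Theorem \ref{thm: main} cannot be dropped.

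\subsection{Dependence on the Number of Maps}
Keep $f(z)=z^2+1$, and let $f_p(z)=z^2+1+1/p$, where $p$ runs over the $N$ primes in $[X,2X]$. On a special curve the two canonical measures pull back to proportional measures at every place. At the place $p$, the measure of $f_p$ has no atoms, while the other measures are point masses. So no two of these maps are related. Put
\[ \rho=\mu_f-\frac1N\sum_p\mu_{f_p}. \]
Its Archimedean energy tends to $0$ as $X\to\infty$. By (\ref{eq: green}), its energy at each of the $N$ primes is $O(N^{-2}\log X)$, and it vanishes at all other places. So $\|\rho\|\to0$, while $\mu_f$ has coefficient $1$. The constant in Theorem \ref{thm: main} must therefore depend on $n$.

\end{document}
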